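\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mb}{\medskip\noindent}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\deme}{\noindent{\bf Proof : }}
\newcommand{\findem}{\hfill$\square$\medskip}

\begin{document}

\title{On Maximal $L^p$-regularity for the\\ Porous Medium Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove maximal $L^p$-regularity for nonnegative solutions of the Cauchy problem
$$\partial_t u-\Delta u^m=f,\qquad m>1,$$
on $\R^n$. For $1<p\le 3$, the functions $\partial_tu$ and $D^2u^m$ belong to $L^p$ for all data in $L^1\cap L^p$ if and only if $(m-2)p<m-1$. This criterion is valid for every $p\in(1,\infty)$ when $m\ge 5/2$, when $n=1$, and when $m<1+1/\sqrt n$. A weak type $(1,1)$ estimate holds for all $m$. The main tool is an extrapolation theorem, which deduces maximal regularity from a local gradient estimate for solutions without source.
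\end{abstract}

\mb {\bf Key-words :} Maximal regularity, porous medium equation, good-$\lambda$ inequality, obstacle decomposition.

\mb {\bf AMS Classification :} 35K65, 35B65, 35B45, 42B37.

\tableofcontents

\section{Introduction}

Let $m>1$, $n\ge1$, $J=(0,T)$ with $0<T<\infty$, and $X=J\times\R^n$. We are interested in the Cauchy problem
\begin{equation}\tag{CP}
\left\{\begin{array}{ll}
\partial_tu-\Delta u^m=f^+-f^-{\bf 1}_{\{u>0\}} & \text{in } X,\\
u(0)=0,\quad u\ge0, &
\end{array}\right.
\end{equation}
where $f=f^+-f^-$ is given. For $f\ge0$ this is the usual porous medium equation with source $f$. For general $f$, the indicator function says that a sink cannot remove mass where there is none.

\begin{defn}\label{def:mr}
Let $1<p<\infty$. A strong $L^p$-solution is a nonnegative function $u\in L^\infty(J;L^1)\cap W^{1,p}(J;L^p)$, with $u^m\in L^1(X)$ and $D^2u^m\in L^p(X)$, which satisfies {\rm (CP)} almost everywhere. We say that {\rm (CP)} has maximal $L^p$-regularity if, for every $f\in L^1(X)\cap L^p(X)$, there is a unique strong $L^p$-solution and
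\begin{equation}\label{MR}
\|\partial_tu\|_{L^p(X)}+\|D^2u^m\|_{L^p(X)}+\big\||\nabla u^{m/2}|^2\big\|_{L^p(X)}\le C\|f\|_{L^p(X)},
\end{equation}
with $C$ depending only on $m$, $n$ and $p$.
\end{defn}

\noindent For a function with this regularity, $\partial_tu$ and $\Delta u^m$ vanish almost everywhere on $\{u=0\}$. So every nonnegative strong solution of $\partial_tu-\Delta u^m=f$ with $u(0)=0$ solves (CP), whatever the sign of $f$.

\mb For linear equations $\partial_tu-Lu=f$, maximal regularity is well understood. We mention D.~Lamberton \cite{L}, M.~Hieber and J.~Pr\"uss \cite{HP}, T.~Coulhon and X.T.~Duong \cite{CD}, L.~Weis \cite{W}, and the recent explicit bounds of \cite{EGH}. The works of S.~Blunck and P.C.~Kunstmann \cite{BK} and of F.~Bernicot and J.~Zhao \cite{BZ} show that no heat kernel is needed: the $L^2$ theory, together with localized estimates for the evolution without source, gives maximal regularity for an interval of exponents. We look for a principle of this kind when the diffusion is nonlinear and degenerate.

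\mb For the parabolic $p$-Laplace equation, an $L^2$ theory of second derivatives is given in \cite{CM}, and gradient estimates in terms of the source in \cite{ABDM}. The porous medium equation has difficulties of its own. Its flow contracts the $L^1$ distance but not, in general, the other $L^p$ distances. Its solutions have free boundaries, where $\partial_tu$ is unbounded if $m>2$. For $m\ge3$ even the $L^2$ estimate is false. Ph.~B\'enilan and R.~Gariepy \cite{BG} obtain $\partial_tu\in L^1$ from regularity of $f$ in time. For sources which are only integrable, B.~Gess, J.~Sauer and E.~Tadmor \cite{GST} prove fractional Sobolev regularity, of order less than one in time. Higher integrability of the gradient is due to U.~Gianazza and S.~Schwarzacher \cite{GS}.

\mb The closest result on $\partial_t u$ that we know concerns the equation without source. It is due to Ph.~B\'enilan \cite{Be} (see also \cite{V}).

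\begin{thm}\label{th:benilan}
Let $u$ solve $\partial_tu=\Delta u^m$ with a nonnegative initial value in $L^1\cap L^\infty(\R^n)$. Then $\partial_tu\in L^p_{loc}((0,\infty)\times\R^n)$ for $1\le p<1+\frac1m$.
\end{thm}

\noindent The Barenblatt solutions show that, for $m>2$, one cannot reach the exponent $1+\frac1{m-2}$. Our main result says that this is the true threshold in a large range of parameters, and that it remains so for arbitrary sources.

\begin{thm}\label{th:main}
Let $m>1$ and $1<p<\infty$. Assume that at least one of the following holds :
$$p\le3,\qquad m\ge\frac52,\qquad n=1,\qquad m<1+\frac1{\sqrt n}.$$
Then {\rm (CP)} has maximal $L^p$-regularity if and only if
\begin{equation}\label{cond}
(m-2)\,p<m-1.
\end{equation}
In addition, for every $m>1$ there is $C=C(m,n)$ such that these solutions satisfy
\begin{equation}\label{weak}
\big|\{|\partial_tu|+|D^2u^m|>\lambda\}\big|\le \frac C\lambda\|f\|_{L^1(X)}\qquad\text{for all }\lambda>0.
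\end{equation}
\end{thm}

\begin{rem}
Condition \eqref{cond} is necessary in all cases. We do not decide whether it is sufficient when $n\ge2$, $1+1/\sqrt n\le m<5/2$ and $p>3$. There, Theorem \ref{th:extra} reduces the estimate to a local question about solutions without source. Solutions which change sign are not treated.
\end{rem}

\noindent The proof first reduces \eqref{MR} to the bound for $|\nabla u^{m/2}|^2$, by applying the linear theory on thin level sets of $u$. For $2\le p\le3$ this bound comes from a Lyapunov functional. The main difficulty is the range $p<2$, which is the only one left when $m\ge3$. There is then no exponent from which to interpolate, and we use an extrapolation theorem instead.

\mb Several ingredients have predecessors. The decomposition of the source by an obstacle problem (Lemma \ref{lem:obstacle}) is a nonlinear parabolic form of the one used by Y.~Ouyang, D.~Spector and C.B.~Stockdale \cite{OSS} for Riesz transforms. Good-$\lambda$ inequalities obtained by comparison with a homogeneous equation go back to L.~Caffarelli and I.~Peral \cite{CP}, and intrinsic cylinders to E.~DiBenedetto. For $P=2$, the computation in Proposition \ref{prop:entropy} is close to those of N.~David and B.~Perthame \cite{DP} and of T.~Alazard and D.~Bresch \cite{AB}; we integrate by parts systematically, as in \cite{JM}. The Bernstein estimate in Proposition \ref{prop:local} is classical (compare \cite{LNVV}). To our knowledge, Theorem \ref{th:main} and the extrapolation theorem are new.

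\mb Section \ref{sec2} contains the classical facts that we use and two lemmas. In Section \ref{sec3} we state the extrapolation theorem, check its assumption, and deduce maximal regularity. Section \ref{sec4} proves the extrapolation theorem. The last section treats the necessity of \eqref{cond}, the estimate \eqref{weak}, and the improvement of Theorem \ref{th:benilan}.

\section{Preliminaries}\label{sec2}

We put $\theta=1-1/m$. For $u\ge0$ we write $v=u^m$, so that $\partial_tv=mv^\theta\partial_tu$, and
$$\Gamma=\Gamma(u):=\frac{|\nabla v|^2}{v}=4|\nabla u^{m/2}|^2\ \text{ on }\{u>0\},\qquad \Gamma:=0\ \text{ on }\{u=0\}.$$
A {\em local solution with source $f$} is a continuous function $u\ge0$, with $\nabla v\in L^2_{loc}$, such that $\partial_tu-\Delta v=f$ in the sense of distributions. It is {\em free} if $f=0$. We denote by $W^{1,2}_r$ the space of functions with one time derivative and two space derivatives in $L^r$.

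\mb The equation has two independent scalings. For $c,\lambda>0$, the function
\begin{equation}\label{scaling}
\hat u(t,x)=c^{-1}u\Big(t_0+\frac c\lambda\,t,\ x_0+\sqrt{c^m/\lambda}\;x\Big)
\end{equation}
has source $f/\lambda$, and $\Gamma(\hat u)=\Gamma(u)/\lambda$, at corresponding points. For $z=(t,x)$ we set
$$Q_c(z):=(t-c,t+c)\times B(x,c^{m/2}),\qquad Q_c:=Q_c(0).$$
These cylinders are the balls of a quasi-distance for which Lebesgue measure is doubling. More precisely,
\begin{equation}\label{quasi}
z'\in Q_c(z)\quad\Longrightarrow\quad z\in Q_c(z')\ \text{ and }\ Q_c(z')\subset Q_{4c}(z).
\end{equation}

\noindent We need three classical facts. The first combines the continuity estimates of \cite{D1,S} with the theory of uniformly parabolic equations \cite{LSU}. The second is the intrinsic Harnack inequality \cite{D2}. The third follows by raising the boundary values; see \cite[Chapter 1]{DK}.

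\begin{prop}\label{prop:classical}
\begin{itemize}
\item[(a)] Let $u_j$ be local solutions in an open set, with $u_j$ and their sources uniformly bounded. A subsequence converges locally uniformly to a local solution $u$, whose source is the weak$^*$ limit of the sources. On each compact subset of $\{u>0\}$, this subsequence is eventually bounded in $W^{1,2}_r$ for all finite $r$, and $\nabla u_j\to\nabla u$ uniformly.
\item[(b)] There are $C_1,C_2$, depending on $m$ and $n$, such that a free local solution with $u(t,x)=c>0$ satisfies
$$u(t+C_2\rho^2c^{1-m},\cdot)\ge c/C_1\quad\text{on }B(x,\rho),$$
provided that its domain contains a fixed multiple of the cylinder with center $(t,x)$, radius $\rho$ and length $\rho^2c^{1-m}$.
\item[(c)] A free local solution in $Q_1$ is, in $Q_{3/4}$, the locally uniform limit of uniformly bounded smooth positive free solutions.
\end{itemize}
\end{prop}

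\noindent The a priori estimates are proved on a torus $\T=\R^n/N\mathbb Z^n$. Functions on $\T$ are also viewed as periodic functions on $\R^n$.

\begin{defn}
A regular solution is a local solution $u$ on $\R\times\T$ which is constant for $t\le0$, lies between two positive constants, and has its source $f$ in $L^1\cap L^\infty(\R\times\T)$.
\end{defn}

\noindent No constant in our estimates will depend on $N$, on $T$, or on the bounds of $u$. A regular solution is locally in $W^{1,2}_r$ for all finite $r$. Multiplying the equation by $v$ gives $\nabla v\in L^2(\R\times\T)$, and therefore
\begin{equation}\label{finite}
\Gamma(u)\in L^1(\R\times\T).
\end{equation}
Between positive barriers the equation is uniformly parabolic, so the auxiliary problems below are solvable by \cite{LSU}.

\mb From the linear theory we use the following. For $1<p<\infty$ there is $M=M(n,p)$ such that, for all $a>0$ and all $h\in W^{1,2}_p(J\times\T)$ which are constant at $t=0$,
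\begin{equation}\label{heat}
\|\partial_th\|_p\le M\|\partial_th-a\Delta h\|_p,\qquad \|D^2h\|_p\le M\|\Delta h\|_p.
\end{equation}
The independence of $a$, $N$ and $T$ follows by scaling.

\begin{lem}\label{lem:levels}
Let $1<p<\infty$. Every regular solution satisfies, with norms on $J\times\T$,
$$\|\partial_tu\|_p+\|D^2v\|_p\le C\big(\|f\|_p+\|\Gamma\|_p\big).$$
\end{lem}

\deme Choose $\delta\in(0,1/2)$ such that $|1-y^{-\theta}|\le1/(2M)$ for $|y-1|\le\delta$. Fix a nonzero function $\eta\in C_c^\infty(1-\delta,1+\delta)$. For $c>0$, put $a=mc^\theta$ and $h=\int_0^v\eta(y/c)\,dy$. With $\eta$ and $\eta'$ evaluated at $v/c$, the equation gives
$$\partial_th-a\Delta h=\big(1-(v/c)^{-\theta}\big)\partial_th+a\eta f-a\,\frac vc\,\eta'\,\Gamma.$$
We apply \eqref{heat} and absorb the first term on the right. Since $\partial_th=a(v/c)^\theta\eta\,\partial_tu$, we obtain
$$\int|\eta(v/c)|^p|\partial_tu|^p\le C\int_{\{|v/c-1|\le\delta\}}\big(|f|^p+\Gamma^p\big).$$
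Integration with respect to $dc/c$ bounds $\partial_tu$. The bound for $D^2v$ follows from $\Delta v=\partial_tu-f$ and \eqref{heat}. \findem

\noindent The next lemma replaces the Calder\'on--Zygmund decomposition.

\begin{lem}\label{lem:obstacle}
Let $u$ be a regular solution with source $f$, and let $\lambda>0$. There is a regular solution $\tilde u$, with source $\tilde f$ and the same initial value, such that $\inf u\le\tilde u\le\sup u$, $|\tilde f|\le\lambda$ and $\|\tilde f\|_1\le\|f\|_1$. The set $E=\{u\ne\tilde u\}$ satisfies
\begin{equation}\label{E}
\lambda|E|\le\int_E|f|\le 2\int_{\{|f|>\lambda/2\}}|f|.
\end{equation}
Almost everywhere outside $E$, we have $\partial_tu=\partial_t\tilde u$, $D^2u^m=D^2\tilde u^m$ and $\Gamma(u)=\Gamma(\tilde u)$.
\end{lem}

\deme For $\delta>0$, solve
$$\partial_tu_\delta-\Delta u_\delta^m=\lambda\tanh\big((u-u_\delta)/\delta\big),\qquad u_\delta=u\ \text{ for }t\le0.$$
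The constants $\inf u$ and $\sup u$ are barriers. By Proposition \ref{prop:classical}(a), a sequence $u_{\delta_j}$ with $\delta_j\to0$ converges to a local solution $\tilde u$. Its source satisfies $|\tilde f|\le\lambda$, and $\tilde f=\lambda\sgn(u-\tilde u)$ on $E$.

Two Sobolev functions have the same derivatives almost everywhere on the set where they coincide. This gives the last assertion, and also $\tilde f=f$ almost everywhere outside $E$. Since $u-\tilde u$ and $u^m-\tilde u^m$ have the same sign, Kato's inequality yields
$$\partial_t|u-\tilde u|\le\Delta|u^m-\tilde u^m|+(|f|-\lambda){\bf 1}_E.$$
Integrating over $(0,t)\times\T$ and letting $t\to\infty$, we get $\lambda|E|\le\int_E|f|$. Hence $\|\tilde f\|_1\le\|f\|_1$. Finally
$$\int_E|f|\le\frac\lambda2|E|+\int_{\{|f|>\lambda/2\}}|f|\le\frac12\int_E|f|+\int_{\{|f|>\lambda/2\}}|f|,$$
which completes \eqref{E}. \findem

\section{An extrapolation theorem and its application to maximal regularity}\label{sec3}

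By Lemma \ref{lem:levels}, it remains to estimate $\Gamma$. Our assumption is local and involves only free solutions.

\begin{defn}
Let $r>1$. We say that $({\mathcal L}_r)$ holds if there is $C_0$ such that
$$\int_{Q_{1/2}}\Gamma(u)^r\le C_0$$
for every free local solution $u$ in $Q_1$ with $0\le u\le1$.
\end{defn}

\noindent The following theorem is proved in Section \ref{sec4}.

\begin{thm}\label{th:extra}
Assume $({\mathcal L}_r)$ and let $1<p<r$. Then every regular solution satisfies
$$\|\Gamma(u)\|_{L^p(\R\times\T)}\le C\|f\|_{L^p(\R\times\T)},$$
with $C$ depending only on $m,n,p,r$ and $C_0$.
\end{thm}

\noindent To check $({\mathcal L}_r)$, and to treat $p\ge2$ directly, we use one differential inequality.

\begin{prop}\label{prop:entropy}
Let $P\ge2$ and $0\le s<1$ satisfy
\begin{equation}\label{beta}
\beta:=\frac{P-1-s}{2P-1}<\frac1m.
\end{equation}
Assume that $P=2$, or that $s=0$ and $P\le3$, or that $n=1$. Let $u$ be a smooth positive solution with source $f$, and put $\omega=v^s\Gamma^{P-2}$. Then
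\begin{equation}\label{entropy}
\partial_t(u\,\omega\,\Gamma)+c_0\,\omega\big(|D^2v|^2+\Gamma^2\big)\le\dv V+C\omega f^2,
\end{equation}
where $V$ is a $C^1$ vector field with $|V|\le C\omega(|D^2v|+\Gamma+|f|)|\nabla v|$. The constants $c_0,C>0$ depend only on $m,n,P,s$.
\end{prop}

\deme Put $q=2P-2$ and $d=P-2-s$. Then $\omega=v^{-d}|\nabla v|^{q-2}$, $(q+1)\beta=d+1$ and $0<\beta<1/2$. Write $H=D^2v$ and $e=\nabla v/|\nabla v|$; at critical points of $v$, let $e$ be any unit vector. Set $H_{ee}=He\cdot e$ and
$$\alpha=H_{ee}-\beta\Gamma,\qquad\tau=\Delta v-H_{ee},\qquad R=|H|^2-H_{ee}^2+(q-2)\big(|He|^2-H_{ee}^2\big).$$
Note that $R\ge0$ and $|H|^2\le R+(\alpha+\beta\Gamma)^2$.

The fields $V_1=\omega\Gamma\nabla v$ and $V_2=\omega(\Delta v\,\nabla v-H\nabla v)$ are $C^1$, because $q\ge2$. We have
\begin{align*}
\dv V_1&=\omega\Gamma\big[\Delta v+qH_{ee}-(d+1)\Gamma\big]=\omega\Gamma\big[\tau+(q+1)\alpha\big],\\
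\dv V_2&=\omega\big[(\Delta v)^2-|H|^2+(q-2)(H_{ee}\Delta v-|He|^2)-d\,\Gamma\tau\big]\\
&=\omega\big[\tau^2+q\alpha\tau+(1-\beta)\Gamma\tau-R\big],
\end{align*}
where we used $q\beta-d=1-\beta$. Next, $u\omega\Gamma=v^{-\theta-d}|\nabla v|^q$ and $\partial_tv=mv^\theta\partial_tu$, so
\begin{align}
\frac{\partial_t(u\omega\Gamma)}{mq}&=\dv(\omega\,\partial_tu\,\nabla v)-\omega\,\partial_tu\Big[\Delta v+(q-2)H_{ee}-\frac{q-1}q(\theta+d)\Gamma\Big]\nonumber\\
&=\dv(\omega\,\partial_tu\,\nabla v)-\omega\,\partial_tu\big[\tau+(q-1)\alpha+k\Gamma\big].\label{dt}
\end{align}
Here $k=\frac{q-1}q\big(\frac1m-\beta\big)$, which is positive by \eqref{beta}. Define
$$\nu=\frac{(q-1)\beta+k}{q+1},\qquad\mu=\frac{2\beta+qk}{(q+1)(1-\beta)}.$$
Since $\Delta v=\tau+\alpha+\beta\Gamma$, expanding the product gives
\begin{align}
\omega\,\Delta v\big[\tau+(q-1)\alpha+k\Gamma\big]&=\dv(\nu V_1+\mu V_2)\nonumber\\
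&\quad+\omega\big[(1-\mu)(\tau^2+q\alpha\tau)+(q-1)\alpha^2+k\beta\Gamma^2+\mu R\big].\label{squares}
\end{align}
Indeed, $\nu$ is chosen to cancel the term in $\Gamma\alpha$, and $\mu$ the term in $\Gamma\tau$.

We have $0<\mu<1$, because $2\beta<2(1-\beta)$ and $qk<(q-1)(1-\beta)$. The quadratic form in $(\tau,\alpha)$ in \eqref{squares} is then positive definite exactly when $\mu>(1-2/q)^2$. This is clear if $P=2$. If $s=0$ and $P\le3$, then $2\le q\le4$ and $\beta=q/(2q+2)$, so
$$\mu>\frac{2q}{(q+1)(q+2)}\ge\frac4{15}>\frac14\ge\Big(1-\frac2q\Big)^2.$$
If $n=1$, then $\tau=0$ and no condition is needed. In each case the last bracket of \eqref{squares} is bounded below by a positive multiple of $|H|^2+\Gamma^2$. We insert $\partial_tu=\Delta v+f$ in \eqref{dt}, and use Young's inequality for the term containing $f$. This gives \eqref{entropy}. \findem

\begin{prop}\label{prop:local}
Property $({\mathcal L}_r)$ holds in each of the following cases :
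\begin{itemize}
\item[(i)] $1<r<2$ and $(m-2)r<m-1$;
\item[(ii)] $m<1+1/\sqrt n$ and $1<r<\infty$.
\end{itemize}
\end{prop}

\deme By Proposition \ref{prop:classical}(a), (c) and Fatou's lemma, it suffices to consider smooth free solutions in $Q_{3/4}$ with $0<u\le2$. Fix $\zeta\in C_c^\infty(Q_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q_{1/2}$.

\mb $1-)$ Proof of (i). For $0<\sigma<1$, multiply the equation by $\zeta u^{-\sigma}$ and integrate by parts:
\begin{equation}\label{flux}
\frac\sigma m\int\zeta u^{-\sigma}\Gamma=-\frac1{1-\sigma}\int u^{1-\sigma}\partial_t\zeta-\frac m{m-\sigma}\int u^{m-\sigma}\Delta\zeta\le C.
\end{equation}
Now take $P=2$ in Proposition \ref{prop:entropy}. Condition \eqref{beta} becomes $ms>m-3$. Multiply \eqref{entropy} by $\zeta^4$ and integrate. Since $u$ is bounded and $|\nabla v|=\sqrt{v\Gamma}$, we find
$$\int\zeta^4v^s\big(|D^2v|^2+\Gamma^2\big)\le C\int_{Q_{3/4}} v^s\Big[\zeta^2\Gamma+\zeta^2\big(|D^2v|+\Gamma\big)\,\zeta\,\Gamma^{1/2}\Big].$$
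Young's inequality gives
\begin{equation}\label{weighted}
\int_{Q_{1/2}}u^{ms}\Gamma^2\le C\qquad\text{if }0\le s<1\text{ and }ms>m-3.
\end{equation}
If $m<3$, we take $s=0$ and the proof is complete. If $m\ge3$, let $\eta=1-(m-2)(r-1)$, which belongs to $(0,1)$. Then
$$\Gamma^r=\big(u^{-1+\eta}\Gamma\big)^{2-r}\big(u^{m-3+\eta}\Gamma^2\big)^{r-1},$$
and we conclude by H\"older's inequality, \eqref{flux} and \eqref{weighted}.

\mb $2-)$ Proof of (ii). Let $W=u^{m/2}$, $Z=|\nabla W|^2=\Gamma/4$ and $a=mW^{2\theta}$. Then $\partial_tW=a(\Delta W+Z/W)$, and differentiation gives
$$\frac{\partial_tZ}a-\Delta Z=-2|D^2W|^2+4\theta\frac ZW\Delta W-2(1-2\theta)\frac{Z^2}{W^2}+2\frac{\nabla W\cdot\nabla Z}W.$$
Where $Z>0$, we can write $\Delta W=\nabla W\cdot\nabla Z/(2Z)+\tau$ with $\tau^2\le(n-1)|D^2W|^2$. Hence
$$\frac{\partial_tZ}a-\Delta Z\le-2\delta\frac{Z^2}{W^2}+(2+2\theta)\frac{\nabla W\cdot\nabla Z}W,$$
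where $\delta=1-2\theta-(n-1)\theta^2=\big(1-n(m-1)^2\big)/m^2>0$.

At a positive maximum of $\zeta^2Z$ we have $\zeta\nabla Z=-2Z\nabla\zeta$, $\zeta\partial_tZ=-2Z\partial_t\zeta$ and $\zeta^2\Delta Z\le CZ$. Multiplying the last inequality for $Z$ by $\zeta^2W^2/Z$, we get at this point
$$2\delta\,\zeta^2Z\le C\big(\zeta Z^{1/2}W+W^2+W^{2-2\theta}\big).$$
As $W$ is bounded, so is $\zeta^2Z$. Thus $\Gamma\le C$ on $Q_{1/2}$. \findem

\noindent We can now prove the positive part of Theorem \ref{th:main}.

\begin{thm}\label{th:positive}
Assume \eqref{cond}, and that $p\le3$, or $n=1$, or $m<1+1/\sqrt n$. Then {\rm (CP)} has maximal $L^p$-regularity. The same is true whenever $({\mathcal L}_r)$ holds for some $r>p$. If $f\ge0$, the strong solution is the usual solution of the porous medium equation.
\end{thm}

\noindent The case $m\ge5/2$ is included, since \eqref{cond} then forces $p<3$.

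\medskip
\deme $1-)$ A priori estimate. We claim that every smooth regular solution, whose source is supported in $\bar J\times\T$, satisfies
\begin{equation}\label{apriori}
\|\partial_tu\|_p+\|D^2v\|_p+\|\Gamma\|_p\le C\|f\|_p\qquad\text{on }J\times\T.
\end{equation}
By Lemma \ref{lem:levels}, it suffices to bound $\Gamma$. If $({\mathcal L}_r)$ holds for some $r>p$, this is Theorem \ref{th:extra}. By Proposition \ref{prop:local}, that covers the cases $p<2$ and $m<1+1/\sqrt n$. In these cases smoothness is not needed.

In the remaining cases $p\ge2$, and Proposition \ref{prop:entropy} applies with $P=p$ and $s=0$, for which \eqref{beta} is exactly \eqref{cond}. We integrate \eqref{entropy} over $J\times\T$. Since $\Gamma=0$ at $t=0$, we get $\int\Gamma^p\le C\int\Gamma^{p-2}f^2$. H\"older's inequality gives $\|\Gamma\|_p\le C\|f\|_p$.

\mb $2-)$ Existence. Let $f\in L^1\cap L^p(X)$. Choose nonnegative $g_j,h_j\in C_c^\infty(X)$ converging to $f^+,f^-$ in $L^1\cap L^p$. Choose tori $\T_j$ whose fundamental cubes exhaust $\R^n$ and contain the spatial supports of $g_j,h_j$. Let $\chi_j:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/j]$ and to $1$ on $[2/j,\infty)$. On $\R\times\T_j$, solve
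$$\partial_tu_j-\Delta u_j^m=f_j:=g_j-\chi_j(u_j)h_j,\qquad u_j=1/j\ \text{ for }t\le0.$$
The maximum principle gives $1/j\le u_j\le1/j+T\|g_j\|_\infty$. So $u_j$ is a smooth regular solution and satisfies \eqref{apriori}. Moreover
\begin{equation}\label{mass}
\int_{\T_j}\big(u_j(t)-1/j\big)\le\int_0^t\|g_j\|_{L^1(\T_j)}.
\end{equation}

The space-time gradient of $\arctan(u_j^m)$ is bounded by $m|\partial_tu_j|+\Gamma(u_j)^{1/2}$. By Rellich's theorem and \eqref{mass}, a subsequence of $u_j$ converges almost everywhere in $X$ to a function $u\in L^\infty(J;L^1)$. The sets $\{u_j(t)>1\}$ have bounded measure. So Poincar\'e's inequality bounds $u_j^{m/2}$ in $L^{2p}(J\times B)$ for every large ball $B$. It follows that $u_j\to u$ and $u_j^m\to u^m$ in $L^1(J\times B)$.

By weak lower semicontinuity, $u$ satisfies \eqref{MR}. Also $u(0)=0$. Poincar\'e's inequality for $(u^{m/2}-1)^+$, whose support has bounded measure at each time, gives $u^m\in L^1(X)$.

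If $\chi$ is a weak$^*$ limit of $\chi_j(u_j)$, then $\partial_tu-\Delta u^m=f^+-\chi f^-$, and $\chi=1$ almost everywhere on $\{u>0\}$. On $\{u=0\}$ the left-hand side vanishes almost everywhere. Since $f^+f^-=0$, this forces $f^+=\chi f^-=0$ there. Thus $u$ solves (CP).

\mb $3-)$ Uniqueness. Let $u,\hat u$ be strong solutions with data $f,\hat f$, possibly for two different exponents. The right-hand side of (CP) is at least $f$, and equals $f$ on $\{u>0\}$. So Kato's inequality gives
$$\partial_t|u-\hat u|\le\Delta|u^m-\hat u^m|+|f-\hat f|.$$
We test with cut-off functions $\zeta(x/\rho)$ and let $\rho\to\infty$. Since $u^m,\hat u^m\in L^1(X)$, we obtain
\begin{equation}\label{contraction}
\|u(t)-\hat u(t)\|_1\le\|f-\hat f\|_{L^1(X)}.
\end{equation}

Finally let $f\ge0$. If $f$ is bounded, we can take $\|g_j\|_\infty\le\|f\|_\infty$, so $u$ is bounded. Distributional solutions in $L^1\cap L^\infty$ are unique \cite{BC}, so $u$ is the usual solution. The general case follows from \eqref{contraction}, which the usual solutions also satisfy \cite{V}. \findem

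\section{Proof of Theorem \ref{th:extra}}\label{sec4}

We assume $({\mathcal L}_r)$ throughout this section. The main step is the following good-$\lambda$ inequality for small sources.

\begin{prop}\label{prop:good}
There are $\eps\in(0,1/2)$ and $C_*$ with the following property. For each $K\ge1$ there is $\gamma>0$ such that, for all $\lambda>0$ and all regular solutions with $|f|\le\gamma\lambda$,
\begin{equation}\label{good}
|\{\Gamma>K\lambda\}|\le C_*K^{-r}\,|\{\Gamma>\eps\lambda\}|.
\end{equation}
\end{prop}

\noindent It is essential that $\eps$ and $C_*$ do not depend on $K$. The proof compares $u$ with a free solution. This comparison says nothing about $\Gamma$ where the free solution vanishes, and a stopping time will remove that region. It rests on the next lemma.

\begin{lem}\label{lem:flat}
Let $u$ be a free local solution. For almost every $z\in\{u=0\}$, we have $\sup_{Q_c(z)}u\le c/2$ for all sufficiently small $c$.
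\end{lem}

\deme Almost every $z\in\{u=0\}$ is a density point of this set with respect to the cylinders $Q_c(z)$. Fix such a point, and suppose that $\sup_{Q_c(z)}u>c/2$ for arbitrarily small $c$. By continuity there is $(t',x')\in Q_c(z)$ with $u(t',x')=c/2$.

Apply Proposition \ref{prop:classical}(b) at this point, for all $\rho$ with $c^m\le\rho^2\le2c^m$. It shows that $u>0$ on
$$(t'+C_3c,\ t'+2C_3c)\times B(x',c^{m/2}),\qquad C_3=2^{m-1}C_2.$$
This set fills a fixed proportion of $Q_{C_4c}(z)$, for a suitable $C_4=C_4(m,n)$. That contradicts the choice of $z$. \findem

\noindent Call {\em admissible} a local solution on $\R^{1+n}$ which lies between two positive constants and has a bounded source. For such a solution, define the stopping level
$$c(z)=c_u(z):=\min\Big\{c\in2^{\mathbb Z}:\ \sup_{Q_c(z)}u\le c\Big\}.$$
The minimum exists because of the two bounds on $u$. If $c(0)=1$, then
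\begin{equation}\label{normal}
u\le1\ \text{ on }Q_1\qquad\text{and}\qquad\sup_{Q_{1/2}}u>1/2.
\end{equation}

\begin{lem}\label{lem:upper}
For each $K\ge1$ there is $\gamma>0$ such that every admissible solution with $|f|\le\gamma$ and $c(0)=1$ satisfies
$$\big|\{z\in Q_{1/2}:\ c(z)\ge1,\ \Gamma(z)>K\}\big|\le2C_0K^{-r}.$$
\end{lem}

\deme Suppose not. Then, for some $K$, there are solutions $u_j$ with $\|f_j\|_\infty\to0$, for which the corresponding sets $S_j$ have measure larger than $2C_0K^{-r}$. By \eqref{normal} and Proposition \ref{prop:classical}(a), we may assume that $u_j$ converges locally uniformly in $Q_1$ to a free solution $u$ with $0\le u\le1$.

Let $z\in Q_{1/2}$ be a zero of $u$ at which the conclusion of Lemma \ref{lem:flat} holds. Choose a dyadic $c<1$ such that $\overline{Q_c(z)}\subset Q_1$ and $\sup_{Q_c(z)}u\le c/2$. For large $j$ we have $\sup_{Q_c(z)}u_j\le c$. So $c_{u_j}(z)<1$ and $z\notin S_j$.

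If instead $u(z)>0$, then $\Gamma(u_j)(z)\to\Gamma(u)(z)$. Therefore, up to a null set, $\limsup S_j\subset Q_{1/2}\cap\{\Gamma(u)\ge K\}$. By $({\mathcal L}_r)$,
$$\limsup|S_j|\le|\limsup S_j|\le C_0K^{-r},$$
a contradiction. \findem

\begin{lem}\label{lem:lower}
There is $\eps\in(0,1/2)$ such that every admissible solution with $|f|\le\eps$, $c(0)=1$ and $\Gamma(0)>1$ satisfies
$$\big|Q_1\cap\{\Gamma>\eps,\ u>\eps\}\big|\ge\eps.$$
\end{lem}

\deme Suppose not, and take counterexamples $u_j$ for a sequence $\eps_j\to0$. As before, we may assume that they converge in $Q_1$ to a free solution $u$.

If $u(z)>0$ and $\nabla u(z)\ne0$ at some $z\in Q_1$, then $u_j>\eps_j$ and $\Gamma(u_j)>\eps_j$ on a fixed neighborhood of $z$, for large $j$. This is excluded. So $\nabla u=0$ on $\{u>0\}$. By continuity $u$ is independent of $x$, and by the equation it is then constant. This constant is at least $1/2$, by \eqref{normal}. Proposition \ref{prop:classical}(a) now gives $\Gamma(u_j)(0)\to0$, whereas $\Gamma(u_j)(0)>1$. \findem

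\mb {\bf Proof of Proposition \ref{prop:good} :} By \eqref{scaling} we may assume $\lambda=1$; this only changes the size of the torus. Let $\eps$ be given by Lemma \ref{lem:lower}. Given $K$, choose $\gamma\le\eps$ as in Lemma \ref{lem:upper}. For dyadic $c$, define the periodic sets
$$S_c=\{z:\ c(z)=c,\ \Gamma(z)>K\},\qquad B_c=\{\Gamma>\eps,\ \eps c<u\le c\}.$$

Let $z_0\in S_c$. The scaling \eqref{scaling}, centered at $z_0$ with parameters $c$ and $\lambda=1$, maps $Q_c(z_0)$ onto $Q_1$. It preserves $f$ and $\Gamma$, and it divides $u$ and the stopping levels by $c$. So the two lemmas and \eqref{normal} give
$$|S_c\cap Q_{c/2}(z_0)|\le\frac{2C_0}\eps K^{-r}\,|B_c\cap Q_c(z_0)|.$$
Now let $z$ be any point. If $Q_{c/8}(z)$ contains a point $z_0$ of $S_c$, then \eqref{quasi} shows that $Q_{c/8}(z)\subset Q_{c/2}(z_0)$ and $Q_c(z_0)\subset Q_{4c}(z)$. Hence, for every $z$,
$$|S_c\cap Q_{c/8}(z)|\le\frac{2C_0}\eps K^{-r}\,|B_c\cap Q_{4c}(z)|.$$
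We integrate over $z\in\R\times\T$. By Fubini's theorem, with the measures of $S_c$ and $B_c$ now taken in $\R\times\T$,
$$|S_c|\le\frac{|Q_4|}{|Q_{1/8}|}\,\frac{2C_0}\eps K^{-r}\,|B_c|.$$
The sets $S_c$ form a partition of $\{\Gamma>K\}$. The sets $B_c$ are contained in $\{\Gamma>\eps\}$, and each point belongs to at most $1+\log_2(1/\eps)$ of them. Summation over $c$ gives \eqref{good}. \findem

\mb {\bf End of the proof of Theorem \ref{th:extra} :} Since $p<r$, we can fix $K\ge1$ such that
$$C_*K^{p-r}\eps^{-p}\le1/2.$$
Let $\gamma$ correspond to this $K$. Let $u$ be any regular solution and $\lambda>0$. Apply Lemma \ref{lem:obstacle} at height $\gamma\lambda$. The solution $\tilde u$ satisfies \eqref{good}, and $\Gamma(\tilde u)=\Gamma(u)$ almost everywhere outside $E$. With \eqref{E}, we deduce
$$|\{\Gamma(u)>K\lambda\}|\le C_*K^{-r}|\{\Gamma(u)>\eps\lambda\}|+\frac{2(1+C_*)}{\gamma\lambda}\int_{\{|f|>\gamma\lambda/2\}}|f|.$$
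Put $I(\Lambda)=\int\min(\Gamma(u),\Lambda)^p$. This is finite by \eqref{finite}, and nondecreasing in $\Lambda$. Multiply the last inequality by $p\lambda^{p-1}$ and integrate over $0<\lambda<\Lambda$:
$$K^{-p}I(K\Lambda)\le C_*K^{-r}\eps^{-p}I(\eps\Lambda)+C\|f\|_p^p\le\frac12K^{-p}I(K\Lambda)+C\|f\|_p^p.$$
We absorb the first term and let $\Lambda\to\infty$. \findem

\section{Other results}\label{sec5}

\subsection{Necessity of the condition on $p$}

We use a change of time. If $U$ is a free solution on $(0,\infty)\times\R^n$, then
\begin{equation}\label{change}
u(t,x):=t\,U(t^m/m,x)\qquad\text{satisfies}\qquad\partial_tu-\Delta u^m=U(t^m/m,x).
\end{equation}

\begin{prop}
Assume $(m-2)p\ge m-1$. There is a continuous source $f\ge0$, with compact support in $\bar J\times\R^n$, for which {\rm (CP)} has no strong $L^p$-solution.
\end{prop}

\deme Here $m>2$. Take for $U$ the Barenblatt solution started at time $1$:
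$$U(t,x)=(1+t)^{-nb}\Big(1-\frac{(m-1)b}{2m}\,\frac{|x|^2}{(1+t)^{2b}}\Big)_+^{\frac1{m-1}},\qquad b=\frac1{n(m-1)+2}.$$
Define $u$ by \eqref{change}, and let $f(t,x)=U(t^m/m,x)$.

Let $\rho$ denote the distance to the boundary of the support. This boundary moves with positive speed. So, near it, $\partial_tU$ and $|D^2U^m|$ are comparable to $\rho^{-\frac{m-2}{m-1}}$. Thus $u$ is a strong $L^r$-solution for $1<r<\frac{m-1}{m-2}$, but $\partial_tu\notin L^p(X)$. By \eqref{contraction} there is no other strong solution. \findem

\subsection{The endpoint $p=1$}

\begin{prop}
The solutions given by Theorem \ref{th:positive} satisfy \eqref{weak}.
\end{prop}

\deme Fix $r\in(1,2)$, depending only on $m$, with $(m-2)r<m-1$. Let $u_j$ be the approximations in the proof of Theorem \ref{th:positive}. Their sources satisfy $\limsup\|f_j\|_1\le\|f\|_1$. Lemma \ref{lem:obstacle} gives regular solutions $\tilde u_j\ge1/j$ with
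$$\|\tilde f_j\|_1\le\|f_j\|_1,\qquad\|\tilde f_j\|_r^r\le\lambda^{r-1}\|f_j\|_1,\qquad|\{u_j\ne\tilde u_j\}|\le\|f_j\|_1/\lambda.$$
Theorem \ref{th:extra}, Proposition \ref{prop:local} and Lemma \ref{lem:levels} apply to $\tilde u_j$ with exponent $r$. By the compactness argument used for $u_j$, a subsequence converges almost everywhere in $X$ to a function $\tilde u$ such that
$$\|\partial_t\tilde u\|_r^r+\|D^2\tilde u^m\|_r^r\le C\lambda^{r-1}\|f\|_1.$$
By Fatou's lemma, $|\{u\ne\tilde u\}|\le\|f\|_1/\lambda$. Almost everywhere outside this set, $\partial_tu=\partial_t\tilde u$ and $D^2u^m=D^2\tilde u^m$. Chebyshev's inequality now gives \eqref{weak}. \findem

\noindent This completes the proof of Theorem \ref{th:main}.

\subsection{The equation without source}

Maximal regularity gives the decay $1/t$ which characterizes analytic semigroups in the linear case, here in the mean over dyadic time intervals.

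\begin{cor}
Let $m,n,p$ be as in Theorem \ref{th:positive}. Let $U$ solve $\partial_tU=\Delta U^m$ with a nonnegative initial value $U_0\in L^1\cap L^\infty(\R^n)$. Then for all $\tau>0$,
$$\left(\frac1\tau\int_\tau^{2\tau}\Big(\|\partial_tU(t)\|_p^p+\|D^2U^m(t)\|_p^p\Big)dt\right)^{1/p}\le\frac C\tau\|U_0\|_p,$$
with $C=C(m,n,p)$.
\end{cor}

\deme Choose $T$ with $T^m/m=2\tau$. The function $u$ of \eqref{change} is the bounded solution of (CP) with the nonnegative source $f(t)=U(t^m/m)$. We have $\|f(t)\|_p\le\|U_0\|_p$, since the $L^p$ norm of a free solution does not increase \cite{V}. So \eqref{MR} gives
$$\int_0^Tt^{mp}\,\|(D^2U^m)(t^m/m)\|_p^p\,dt\le CT\|U_0\|_p^p.$$
We keep the times for which $t^m/m\ge\tau$, change variables, and use $\partial_tU=\Delta U^m$. \findem

\noindent In particular, for $m\ge5/2$ the bound $1+\frac1m$ in Theorem \ref{th:benilan} can be replaced by $1+\frac1{m-2}$ in every dimension, and the Barenblatt solution shows that this is optimal. For $m<5/2$, all exponents $p\le3$ are allowed.

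\end{document}
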